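# The spectral gap outside generic convex obstacles is half the classical escape rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Dirichlet Laplacian outside three or more smooth strictly convex bodies in $\mathbb R^d$, $d\ge2$, satisfying the no-eclipse condition. Let $\gamma>0$ be the escape rate of the billiard. We prove that, for almost every choice of the shapes, the essential spectral gap is exactly $\gamma/2$. No condition on topological pressure is imposed. In $\mathbb R^3$ this gives exponential decay of local energy, and small-data global existence for quasilinear null-form wave systems, outside every no-eclipse arrangement of almost every collection of strictly convex bodies.

## 1. Introduction

Metcalfe and Sogge [MS] proved small-data global existence for quasilinear null-form wave systems outside any obstacle in $\mathbb R^3$ whose local energy decays exponentially, with a loss of derivatives. They asked whether this decay holds whenever all trapped rays are hyperbolic.

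The basic case is an *Ikawa obstacle*. This is a union $\mathcal O=\mathcal O_1\cup\dots\cup\mathcal O_q\subset\mathbb R^d$ of $q\ge3$ compact convex bodies, with smooth boundaries of positive definite second fundamental form, satisfying the no-eclipse condition
$$\mathcal O_k\cap\operatorname{conv}(\mathcal O_i\cup\mathcal O_l)=\emptyset\qquad(k\notin\{i,l\}).$$
The exterior Dirichlet resolvent $R(\lambda)=(-\Delta-\lambda^2)^{-1}$ continues meromorphically from $\operatorname{Im}\lambda>0$ to $\operatorname{Re}\lambda>0$. Its poles are the resonances. The *essential gap* is
$$\beta_{\rm ess}=\sup\{\beta:\text{ finitely many resonances have }\operatorname{Re}\lambda\ge1,\ \operatorname{Im}\lambda\ge-\beta\}.$$
Let $P(s)$ be the topological pressure of $-s\log J^u$ for the billiard flow on the trapped set, where $J^u$ is the unstable Jacobian. The *escape rate* is $\gamma=-P(1)$. It is always positive [BR].

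### Previous results

*Lower bounds.* Ikawa [Ik] proved $\beta_{\rm ess}\ge-P(1/2)$ when $P(1/2)<0$; see also [Bu, NZ], and [PS] for a small improvement. This pressure condition can fail, for example for three closely spaced discs [GR], or for three long parallel spheroids over those discs. For $d=2$, Vacossin [V1] proved $\beta_{\rm ess}>0$ without it, using the fractal uncertainty principle of [BD]. For $d\ge3$, to my knowledge, no gap was known without a pressure condition. Its existence is a case of Zworski's Conjecture 3 in [Z].

*Upper bounds.* The assertion $\beta_{\rm ess}<\infty$ is Ikawa's modified Lax–Phillips conjecture for these obstacles. Chaubet and Petkov [CP] proved it for analytic boundaries, after results of Ikawa and Stoyanov for small bodies.

*The expected value.* Numerically, resonances cluster near $\operatorname{Im}\lambda=-\gamma/2$ [LSZ]. For convex co-compact hyperbolic surfaces, Jakobson and Naud [JN] conjectured that the gap is $\gamma/2=(1-\delta)/2$, where $\delta$ is the dimension of the limit set. At $\delta=1/2$ the conjectured value is $1/4$ and the best proved value is $1/64$ [CD]. The conjectured value is known for random covers of large degree in bounded frequency windows [CMN].

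### Results

Fix smooth strictly convex bodies $\mathcal B_1,\dots,\mathcal B_q$. Let $\Sigma$ be the disjoint union of their boundaries, with outer normal $\nu_0$.

For each $j\ge1$ choose a finite smooth partition of unity $(\psi_{j\alpha})_\alpha$ on $\Sigma$. We require that $\psi_{j\alpha}\ge0$, that the supports have diameter at most $2^{-j}$ and uniformly bounded overlap, and that $\|\psi_{j\alpha}\|_{C^k}\le C_k2^{jk}$. Let $\omega_{j\alpha}$ be independent random variables with a common density in $C_c^\infty((-1,1))$, and put
$$f_\omega=\eta\sum_{j\ge1}e^{-j^{3/2}}\sum_\alpha\omega_{j\alpha}\psi_{j\alpha}.$$
Every $C^k$ norm of $f_\omega$ is $O(\eta)$. For small fixed $\eta>0$, the surfaces $\{x+f_\omega(x)\nu_0(x)\}$ bound strictly convex bodies $\mathcal B_i(\omega)$.

An *arrangement* is a tuple $\phi=(\phi_1,\dots,\phi_q)$ of rigid motions. Call $(\phi,\omega)$ *admissible* if the bodies $\phi_i\mathcal B_i(\omega)$ satisfy the no-eclipse condition. Below, $R$ and $\gamma$ refer to the obstacle they form.

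**Theorem 1.** *For almost every $\omega$, the following holds for every $\phi$ with $(\phi,\omega)$ admissible. For each $\beta<\gamma/2$ and $\chi\in C_c^\infty(\mathbb R^d)$ there is $C$ such that $R(\lambda)$ has no poles, and*
$$\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le|\lambda|^C,$$
*in the region $\operatorname{Re}\lambda\ge C$, $-\beta\le\operatorname{Im}\lambda\le1$.*

**Theorem 2.** *Fix $\phi$. For almost every $\omega$ with $(\phi,\omega)$ admissible, every $\varepsilon>0$ and all large $\Lambda$, at least $\Lambda^{1-\varepsilon}$ resonances satisfy*
$$1\le\operatorname{Re}\lambda\le\Lambda,\qquad|\operatorname{Im}\lambda+\gamma/2|\le\varepsilon.$$
*In particular, $\beta_{\rm ess}=\gamma/2$.*

Since $\eta$ is arbitrarily small, obstacles with $\beta_{\rm ess}=\gamma/2$ are $C^\infty$-dense among Ikawa obstacles, in every dimension.

**Corollary 3.** *Let $d$ be odd and let the obstacle be as in Theorem 1. Solutions of the Dirichlet wave equation with data supported in $|x|<R_0$ satisfy*
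$$\|\nabla_{t,x}u(t)\|_{L^2(|x|<R_0)}\le Ce^{-ct}\|\nabla_{t,x}u(0)\|_{H^1}.$$
*For $d=3$, the global existence theorem [MS, Theorem 1.1] therefore holds outside the obstacle.*

These are almost-sure statements about the shapes. They do not cover a prescribed shape, such as a round ball, and we do not treat non-convex obstacles.

### The idea

At frequency $\Lambda$, a wave reflected $n=K\log\Lambda$ times is a sum $\sum_wJ_w^{-1/2}e^{i\lambda L_w}$ over rays. The triangle inequality gives Ikawa's bound. Square-root cancellation would give $\gamma/2$; this is the physicists' diagonal approximation, discussed in [FW]. It must hold for arbitrarily large $K$, because fixed powers of $\Lambda$ are lost elsewhere. Random phases have been used for expanding maps at limited logarithmic times [Go].

The new observation is that coarse randomness suffices for every $K$. Bumps of width $\rho=\Lambda^{-o(1)}$ decorrelate two rays unless they hit the same bumps. A ray is determined by the bumps it hits at about $n/\log(1/\rho)$ of its reflections. So each ray is correlated with only $\Lambda^{o(1)}$ others.

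### Conventions

The admissible set is open in the product topology. It is therefore a countable union of compact *boxes* $\mathcal P\times\mathcal U$, where $\mathcal P$ is a coordinate cube of arrangements and $\mathcal U$ restricts only finitely many $\omega_{j\alpha}$. We work in one box, and constants are uniform on it unless stated otherwise. Let $d_0>0$ bound the distances between bodies from below. The letter $\vartheta$ denotes constants in $(0,1)$.

A *parameter* is a coordinate of $\phi$, or the coefficient $s$ in a perturbation $f_\omega+sg$ with $g$ in a bounded subset of $C^\infty(\Sigma)$. Boundary points are labelled by points of $\Sigma$. Labels of endpoints are held fixed when parameters vary.

## 2. Rays

A *word* of length $|w|=n$ is a sequence $w=(w_0,\dots,w_n)$ in $\{1,\dots,q\}$ with consecutive letters distinct. It is *closed* if $w_n=w_0$.

Given vertices $x_k\in\mathcal O_{w_k}$, let $e_k^\pm$ be the unit vector from $x_k$ towards $x_{k\pm1}$. The no-eclipse condition gives $|e_k^-+e_k^+|\ge2c_0>0$. Call $x_k$ a *reflection point* if it lies on $\partial\mathcal O$ and
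$$e_k^-+e_k^+=2\cos\theta_k\,\nu(x_k),\qquad\cos\theta_k>0,$$
where $\nu$ is the outer normal. Then $\cos\theta_k\ge c_0$. Since $e_k^+\cdot(e_k^-+e_k^+)\ge2c_0^2$, we have the following criterion.

**(R)** If $e_k^-+e_k^+$ is normal to $\partial\mathcal O$ at $x_k$ and $e_k^+\cdot\nu(x_k)\ge0$, then $x_k$ is a reflection point.

A *ray* is a sequence in which $x_1,\dots,x_{n-1}$ are reflection points. In a *periodic ray*, indices are taken modulo $n$ and all vertices are reflection points.

**Lemma 4.**

(a) *Each word has exactly one ray with given endpoints. Each closed word has exactly one periodic ray.*

(b) *All derivatives of the vertices with respect to endpoints and parameters are bounded, uniformly in the word. Two rays with the same word satisfy*
$$|x_k-x_k'|\le C\vartheta^k|x_0-x_0'|+C\vartheta^{n-k}|x_n-x_n'|.\tag{2.1}$$

(c) *Suppose that two consecutive vertices of one ray are within a small $\epsilon$ of two consecutive vertices of another, and that both rays continue. Then their next letters agree. If the next vertices are reflection points, they are within $C\epsilon$ of each other.*

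*Proof.* The function $\sum|x_{k+1}-x_k|$ is convex on the product of the bodies. Its gradient in a free vertex is $-(e_k^-+e_k^+)\ne0$, so its minimizers are exactly the rays. They form a convex subset of a product of strictly convex surfaces. This proves (a).

At the minimizer, the Hessian along the boundaries is a nonnegative form plus $\bigoplus2\cos\theta_k\,\mathrm{II}(x_k)$. It is block tridiagonal, cyclically so in the periodic case, with spectrum in a fixed interval $[c,C]$. A Neumann series shows that its inverse has entries $O(\vartheta^{|k-l|})$. In particular the inverse is bounded on $\ell^\infty$. Repeated differentiation of the critical point equations gives (b).

In (c), the two reflected half-lines are $C\epsilon$-close. A half-line leaving one body cannot meet two others. By compactness, two sufficiently close half-lines cannot meet different ones. The last claim follows from $\cos\theta\ge c_0$. ∎

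Write $L_w(x,y)$ for the length of the ray from $x_0=y$ to $x_n=x$. It is a convex function of $(x,y)$. Let $Q_k$ be the curvature operator of the wavefront issued from $y$, just after reflection at $x_k$, and set
$$J_w=\prod_{k=1}^{n-1}\det\bigl(I+|x_{k+1}-x_k|Q_k\bigr).$$

We use the following standard facts [Ik, Bu, PS]. Up to errors $O(1)$, the quantities $L_w$ and $\log J_w$ are Birkhoff sums of two Hölder functions on the space of itineraries: the flight time and the logarithm of the unstable Jacobian. These functions depend continuously on the obstacle and have uniformly bounded Hölder norms. Hence $\gamma$ is continuous, and by [Bo, BR] there is a shift-invariant Gibbs probability measure $\mu$ whose cylinders satisfy
$$\mu[w]\asymp J_w^{-1}e^{\gamma L_w},\qquad\mu[uv]\asymp\mu[u]\,\mu[v]\tag{2.2}$$
whenever $uv$ is a word. Since $q\ge3$, it follows that $\mu[w]\le C\vartheta^{|w|}$. It also follows that the words of length $n$ avoiding a fixed subword have total measure $O(e^{-cn})$.

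## 3. From the resolvent to sums over rays

In this section $\lambda$ lies in an arbitrary fixed horizontal strip and $\operatorname{Re}\lambda\to\infty$. Remainders need only be estimated for each fixed obstacle. Put $\kappa=(d-1)/2$.

Let $H_k(\lambda)$ be the outgoing Poisson operator of the single body $\mathcal O_k$. Define $\mathcal M(\lambda)$ on $L^2(\partial\mathcal O)$ by
$$\mathcal M_{ik}v=-(H_kv)|_{\partial\mathcal O_i}\quad(i\ne k),\qquad\mathcal M_{kk}=0.$$
For $x,y$ on different bodies, put $c(x,y)=\nu(y)\cdot(x-y)/|x-y|$. We use three known facts, which come from the parametrix for one convex body. See [Ge, Appendix II], [NSZ, §6], and the summary in [V2, §2.2].

**(F1)** The kernel of $\mathcal M$ is smooth and holomorphic in $\lambda$, with each derivative polynomially bounded. The resonances are the points where $I-\mathcal M$ is not invertible. Elsewhere,
$$\|\chi R\chi\|\le|\lambda|^C\bigl(1+\|(I-\mathcal M)^{-1}\|\bigr).$$

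**(F2)** With semiclassical parameter $1/\operatorname{Re}\lambda$, the kernel is compactly microlocalized. Its wavefront set lies in the graph of $d_{x,y}|x-y|$ over $\{c(x,y)\ge0\}$.

**(F3)** On compact subsets of $\{c(x,y)>0,\ c(y,x)>0\}$ there is a complete expansion
$$\mathcal M(x,y)\sim\Bigl(\frac{\lambda}{2\pi i}\Bigr)^\kappa e^{i\lambda|x-y|}\sum_{m\ge0}\lambda^{-m}b_m(x,y),\qquad b_0=-\frac{c(x,y)}{|x-y|^\kappa}.$$
Each $b_m$ is a smooth function of $x$, $y$ and a finite jet of the boundary at $y$.

Fact (F3) is geometrical optics. The kernel of $H_k$ is the normal derivative of the Dirichlet Green function of $\mathcal O_k$. On the illuminated side, the coefficients of its expansion are given by the transport equations.

Choose a smooth $\chi_0$ equal to $0$ below $c_0/4$ and to $1$ above $c_0/2$. Let $M$ have kernel $\chi_1\mathcal M$, where $\chi_1(x,y)=\chi_0(c(x,y))\chi_0(c(y,x))$.

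The mixed Hessian of $|x-y|$ is nondegenerate on $\operatorname{supp}\chi_1$. Hörmander's $L^2$ estimate therefore gives $\|M\|\le C$. It also gives $\|M\|\le1/2$ on the line $\operatorname{Im}\lambda=Y$ for a large constant $Y$, since the amplitude then contains the factor $e^{-Y|x-y|}$.

**Lemma 5.** *Wherever $(I-M)^{-1}$ is polynomially bounded, so is $(I-\mathcal M)^{-1}$. On $\operatorname{Im}\lambda=Y$,*
$$\det(I-\mathcal M)=\exp\Bigl(-\sum_{n\ge2}\frac1n\operatorname{tr}M^n+O(|\lambda|^{-\infty})\Bigr).\tag{3.1}$$

*Proof.* Put $E=\mathcal M-M$, and let $A,A'\in\{M,E\}$. By (F2), a chain $x_0,x_1,x_2,x_3$ contributing to the wavefront set of $AEA'$ satisfies the hypothesis of (R) at $x_1$ and at $x_2$. Both are then reflection points, so the kernel of $E$ vanishes near $(x_2,x_1)$. Hence $AEA'=O(|\lambda|^{-\infty})$ in trace norm. The same argument gives $\operatorname{tr}(AE)=O(|\lambda|^{-\infty})$.

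Let $|z|\le1$, and suppose that $W=(I-zM)^{-1}$ is polynomially bounded. Direct multiplication gives
$$(I-z\mathcal M)(I+z\mathcal M+z^2\mathcal MW\mathcal M)=I-z^3\mathcal MEW\mathcal M.$$
The last term is negligible because $W\mathcal M=\mathcal M+zMW\mathcal M$. Since $\mathcal M$ is compact, taking $z=1$ proves the first claim.

On $\operatorname{Im}\lambda=Y$, insert this approximate inverse into
$$\partial_z\log\det(I-z\mathcal M)=-\operatorname{tr}\bigl(\mathcal M(I-z\mathcal M)^{-1}\bigr).$$
We have $\operatorname{tr}\mathcal M=0$. By cyclicity, every other term containing $E$ is negligible. Integrating over $0\le z\le1$ gives (3.1). ∎

Put $M_w=M_{w_nw_{n-1}}\cdots M_{w_1w_0}$, so that $M^n=\sum_{|w|=n}M_w$. The next lemma is the usual iteration of stationary phase [Ik, NZ], with parameters.

**Lemma 6.** *There are coefficients $b_{w,m}(x,y)$, and $A_{w,m}$ for closed $w$, with the following properties. For fixed $m$, they and each of their derivatives in endpoints and parameters are $O(n^CJ_w^{-1/2})$, where $n=|w|$. Moreover,*
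$$(-1)^nA_{w,0}\asymp J_w^{-1/2}.$$
*Given $K$ and $N$, for all large $N'$ and all $n\le K\log|\lambda|$,*
$$M_w(x,y)=\Bigl(\frac\lambda{2\pi i}\Bigr)^\kappa e^{i\lambda L_w(x,y)}\sum_{m<N'}\lambda^{-m}b_{w,m}(x,y)+O(|\lambda|^{-N}),\tag{3.2}$$
$$\operatorname{tr}M_w=e^{i\lambda L_w}\sum_{m<N'}\lambda^{-m}A_{w,m}+O(|\lambda|^{-N}).\tag{3.3}$$
*In (3.3), $w$ is closed and $L_w$ is the length of its periodic ray.*

*Proof.* Adding a letter to $w$ means integrating in $x$ with the phase $\Psi(x)=|x'-x|+L_w(x,y)$. By (R), the only possible critical point on $\operatorname{supp}\chi_1(x',\cdot)$ is the vertex $x_n$ of the extended ray. The Hessian there is at least $c$.

Away from $x_n$ the tangential gradient is bounded below. Indeed, where it is small, the normal component of $-\nabla\Psi$ is at least $c_0$. Convexity then gives
$$0\ge\nabla\Psi(x)\cdot(x_n-x)\ge-|\nabla_{\rm tan}\Psi(x)|\,|x-x_n|+c|x-x_n|^2.$$
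So stationary phase applies uniformly in $w$.

It sends an amplitude $b$ to $\sum_m\lambda^{-m}(D_mb)(x_n)$, where $D_m$ is a differential operator of order at most $2m$. By Lemma 4(b), its coefficients have uniformly bounded derivatives. With $r=|x'-x_n|$, the Hessian has determinant $\cos^2\theta_n\det(Q_n+r^{-1}I)$. Thus
$$D_0=-\chi_1(x',x_n)\det(I+rQ_n)^{-1/2}.$$

The coefficient $b_{w,m}$ is a sum of $O(n^m)$ compositions of these operators, each with at most $m$ factors different from $D_0$. A run of consecutive factors $D_0$ evaluates the amplitude at an earlier vertex and multiplies it by the corresponding cutoffs and factors of $J_w^{-1/2}$. That vertex has bounded derivatives. Each derivative of the product costs at most $Cn$. There are at most $m+1$ runs, which proves the bounds on $b_{w,m}$.

The truncation error at each step is $O(n^{C(N')}e^{Cn}|\lambda|^{\kappa-N'})$. The remaining factors enlarge it by at most $C^n|\lambda|^\kappa$ in the supremum norm. The exponential rates do not depend on $N'$, so (3.2) follows.

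Finally, apply the same stationary phase argument to the convex phase $L_w(x,x)$. Its critical point is the periodic ray. All cutoffs equal $1$ there, and the Hessian is positive definite with uniform bounds. This gives (3.3) and the size and sign of $A_{w,0}$. ∎

## 4. Square-root cancellation

Fix $K$; constants may now depend on it. Let $\Lambda$ be a large power of two, and put
$$j=\bigl\lfloor(\tfrac14\log\Lambda)^{2/3}\bigr\rfloor,\qquad\delta=e^{-j^{3/2}},\qquad\rho=C_*2^{-j}.$$
Choose $C_*$ so that each support of a $\psi_{j\alpha}$, viewed on the obstacle, has diameter at most $\rho/2$. We have
$$\Lambda^{-1/4}\le\delta\le\Lambda^{-1/4+o(1)},\qquad\rho=\Lambda^{-o(1)}.$$

Freeze all variables except $a=(\omega_{j\alpha})_\alpha$, which the box does not restrict when $\Lambda$ is large. Let $\mathbb E$ denote expectation in $a$, and write $\partial_\alpha=\partial/\partial a_\alpha$. All estimates are uniform in the frozen variables.

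The functions $\Lambda^{1/5}\delta\sum_\alpha a_\alpha\psi_{j\alpha}$ are bounded in $C^\infty$. So each $\partial_\alpha$ gains a factor $\Lambda^{-1/5}$ in Lemmas 4 and 6. In particular, vertices move by $O(\Lambda^{-1/5})=o(\rho)$ as $a$ varies.

Put $j_1=\lfloor c_1j\rfloor$, with $c_1>0$ small. Iterating Lemma 4(c) gives the following.

**(S)** Suppose that two rays have pairs of consecutive vertices within $\epsilon\le\rho^{1/3}$ of each other. For the next $3j_1$ steps, as long as both continue, their letters agree and their reflection points stay within $\rho^{-1/4}\epsilon$.

Let $\mathcal W$ be either the family of all rays with prescribed endpoint labels, or the family of all periodic rays. In both cases we index by words and impose $|w|\le K\log\Lambda$, so $\#\mathcal W\le\Lambda^C$.

Let $p\in\{1,2\}$ and $\mathbf u,\mathbf v\in\mathcal W^p$. Write $\mathbf u\sim\mathbf v$ if, at $a=0$, every vertex of a ray in $\mathbf u$ is within $\rho$ of a vertex of a ray in $\mathbf v$, and conversely. The order and multiplicity of the vertices are ignored.

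**Lemma 7.** *Each $\mathbf u$ is related to at most $\mathcal N$ tuples, where $\mathcal N=e^{o(j)}$.*

*Proof.* Let $V$ be the set of vertices of $\mathbf u$, so $\#V\le C\log\Lambda$. Consider a ray whose vertices are all within $\rho$ of $V$. Record its word length $n$. For each $k=0,j_1,2j_1,\dots$ below $n$, also record two points of $V$ within $\rho$ of $x_k$ and $x_{k+1}$.

By (S), this record determines the word. The logarithm of the number of records is at most
$$C\,\frac{\log\Lambda}{j}\,\log\log\Lambda=O\bigl((\log\Lambda)^{1/3}\log\log\Lambda\bigr)=o(j).$$
Apply this to each ray of $\mathbf v$. ∎

**Lemma 8.** *Suppose $\mathbf u\not\sim\mathbf v$. Let*
$$\Phi=\sum_i\sigma_iL_{u_i}-\sum_i\sigma_i'L_{v_i},\qquad\sigma_i,\sigma_i'\in[\Lambda,2\Lambda].$$
*There is $\alpha$ such that $|\partial_\alpha\Phi|\ge c\Lambda\delta$ for all $a$. Moreover, for every $N$ and every smooth $g$,*
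$$|\mathbb E(e^{i\Phi}g)|\le C_N\Lambda^{-3N/4}\max_{m\le N}\sup_a|\partial_\alpha^mg|.$$

*Proof.* By symmetry, assume that a vertex $x$ of $\mathbf u$ is farther than $\rho$ from all vertices of $\mathbf v$. By bounded overlap there is $\alpha$ with $\psi_{j\alpha}(x)\ge c$.

As $a$ varies, $\psi_{j\alpha}$ stays at least $c/2$ at this vertex. Its support stays away from all vertices of $\mathbf v$, including any common endpoints. For each ray in $\mathbf u$ or $\mathbf v$, the first variation of length is therefore
$$\partial_\alpha L_w=-2\eta\delta\sum_k\cos\theta_k\,(\nu\cdot\nu_0)(x_k)\,\psi_{j\alpha}(x_k).$$
The sum runs over reflection points, and $\nu_0$ is carried along by the rigid motion.

This vanishes for the rays of $\mathbf v$. For the rays of $\mathbf u$ all terms have the same sign, and one has size at least $c\delta$. Thus $|\partial_\alpha\Phi|\ge c\Lambda\delta\ge c\Lambda^{3/4}$.

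For $m\ge2$ we have $|\partial_\alpha^m\Phi|\le C_m\Lambda^{3/5}\log\Lambda\le C_m'\Lambda\delta$. Integrate by parts $N$ times against the smooth, compactly supported density of $a_\alpha$. ∎

**Proposition 9.** *Suppose that $|\partial_\alpha^mg_w(a)|\le C_mG_w$ for all $w\in\mathcal W$, all $\alpha$ and all $m\ge0$. Then for $\sigma\in[\Lambda,2\Lambda]$ and $p=1,2$,*
$$\mathbb E\Bigl|\sum_{w\in\mathcal W}g_we^{i\sigma L_w}\Bigr|^{2p}\le C\mathcal N\Bigl(\sum_wG_w^2\Bigr)^p.$$

*Proof.* Expand as a sum over $\mathbf u,\mathbf v\in\mathcal W^p$, and put $G_{\mathbf u}=\prod_iG_{u_i}$. By Lemma 8, the unrelated pairs contribute $O(\Lambda^{-\infty})(\sum G_{\mathbf u})^2$. This is at most $\sum G_{\mathbf u}^2$, since $\#\mathcal W\le\Lambda^C$. By Lemma 7, the related pairs contribute at most
$$C\sum_{\mathbf u\sim\mathbf v}(G_{\mathbf u}^2+G_{\mathbf v}^2)\le2C\mathcal N\sum_{\mathbf u}G_{\mathbf u}^2.\qquad∎$$

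## 5. The resonance-free strip

**Proof of Theorem 1.** Fix a small $\varepsilon>0$. Refine the boxes so that $\gamma$ varies by less than $\varepsilon$ on each. Let $\gamma_-$ be its minimum on our box, and put
$$\mathcal R_\Lambda=\{\sigma-i\beta:\ \Lambda\le\sigma\le2\Lambda,\ -1\le\beta\le(\gamma_--\varepsilon)/2\}.$$
Take $n=\lfloor K\log\Lambda\rfloor$, with $K$ to be chosen, and set
$$F(x,y,\lambda,\phi)=\sum_{|w|=n}e^{i\lambda L_w(x,y)}\sum_{m<N'}\lambda^{-m}b_{w,m}(x,y).$$
If $N'$ is large in terms of $K$, then (3.2) and the Hilbert–Schmidt bound give, for each fixed obstacle,
$$\|M^n\|\le C\Lambda^\kappa\|F\|_{L^2(\Sigma\times\Sigma)}+O(\Lambda^{-1}).\tag{5.1}$$

Let $s=2+\dim\mathcal P$. Any derivative of $F$ of order at most $s$ in $(\sigma,\beta,\phi)$ is a sum covered by Proposition 9. We may take $G_w=\Lambda^{s+1}J_w^{-1/2}e^{\beta L_w}$, evaluated at $a=0$. By (2.2),
$$\sum_{|w|=n}G_w^2\le C\Lambda^{2s+2}\sum_{|w|=n}\mu[w]e^{-\varepsilon L_w}\le C\Lambda^{2s+2-\varepsilon d_0K}.$$
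Apply Proposition 9, integrate in $(x,y,\sigma,\beta,\phi)$, and use Sobolev embedding in $(\sigma,\beta,\phi)$. Since $\mathcal N\le\Lambda$, we obtain
$$\mathbb E\sup_{\lambda\in\mathcal R_\Lambda,\ \phi\in\mathcal P}\|F\|_{L^2}^2\le C\Lambda^{2s+4-\varepsilon d_0K}.$$

Choose $K$ so that the exponent is at most $-2\kappa-3$. By Markov's inequality and Borel–Cantelli, almost surely $\sup\|F\|_{L^2}\le\Lambda^{-\kappa-1}$ for all large dyadic $\Lambda$.

For such $\omega$ and every $\phi\in\mathcal P$, (5.1) gives $\|M^n\|\le1/2$ on $\mathcal R_\Lambda$ once $\Lambda$ is large. Hence
$$\|(I-M)^{-1}\|\le2\sum_{k<n}\|M\|^k\le\Lambda^C.$$
Lemma 5 and (F1) give the resolvent estimate for $\beta\le\gamma/2-\varepsilon$. Finally, let $\varepsilon\to0$ along a sequence and take the union of the countably many null sets. ∎

**Proof of Corollary 3.** For odd $d$, the resolvent is meromorphic on $\mathbb C$, is symmetric under $\lambda\mapsto-\bar\lambda$, and has no real poles [DZ, Chapter 4]. By Theorem 1, the cutoff resolvent is holomorphic and polynomially bounded in some strip $|\operatorname{Im}\lambda|\le c$.

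Shifting the contour in the Laplace inversion formula gives exponential local decay for compactly supported data in the domain of a high power of the Laplacian. Interpolation with conservation of energy reduces the loss to one derivative, as noted in [MS, §1]. This estimate is the only hypothesis that [MS, Theorem 1.1] places on a smooth compact obstacle. ∎

## 6. Most periodic rays are determined by their vertices

The Dirichlet signs $(-1)^n$ in Lemma 6 could cause cancellation between related periodic rays. We rule this out for most rays. Throughout this section $a=0$ and $\tau=\sqrt\rho$.

We fix a large constant $l_0$, and then a larger constant $m_0$. An *alternating block* is a string of consecutive letters from $\{1,2\}$. Call a closed word of length $n\ge\log\Lambda$ *good* if, with indices modulo $n$, it has these two properties:

1. Whenever three of its vertices lie within $\tau$ of three consecutive vertices of some periodic ray, their indices lie in an interval of length $l_0$.
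2. Every $j_1$ consecutive letters contain an alternating block of $2m_0+1$ letters.

Applying property 1 to $(x_{k-1},x_l,x_{k+1})$ shows that
$$|x_k-x_l|\le\tau\quad\Longrightarrow\quad|k-l|\le l_0.\tag{6.1}$$
In particular, good words are primitive.

**Lemma 10.** *If $\log\Lambda\le n\le K\log\Lambda$, the closed words of length $n$ that are not good have total $\mu$-measure at most $e^{-cj}$.*

*Proof.* Property 2 fails on a set of measure at most $Cne^{-cj_1}$, by the remark after (2.2).

For property 1, fix the three offending indices; there are at most $n^3$ choices. Cut the cycle along the longest arc between them, and list them as $k_1\le k_2\le k_3$. Then $k_3-k_1>l_0$. Assume $k_3-k_2\ge l_0/2$; the other case is symmetric.

Fix all letters except the $j_1$ letters following $k_3$. We claim that at most one completion offends at these indices.

Suppose two do, with vertices $x_k$ and $\tilde x_k$, and put $D=|x_{k_3}-\tilde x_{k_3}|$. Their letters agree on $[k_1-n/4,k_3]$. So (2.1) gives
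$$|x_{k_i}-\tilde x_{k_i}|\le C\vartheta^{l_0/2}D+C\vartheta^{n/4},\qquad i=1,2.$$
By Lemma 4(b),(c), each of three consecutive reflection points on given bodies is a Lipschitz function of the other two. Since $\vartheta^{n/4}\ll\tau$, it follows that
$$D\le C\vartheta^{l_0/2}D+C\tau.$$
For $l_0$ large this gives $D\le C\tau$. By (2.1), the same bound holds at $k_3-1$. By (S), the next $j_1$ letters agree, which proves the claim.

By (2.2), the offending words for these indices have total measure at most $C\vartheta^{j_1}$. The lemma follows because $n^3=e^{o(j)}$. ∎

**Lemma 11.** *If $w\sim w'$ and both are good, then they differ only by a cyclic shift and possibly a reversal.*

*Proof.* **Step 1: alternating blocks.** Let $z_1,z_2$ be the vertices of the two-periodic ray between $\mathcal O_1$ and $\mathcal O_2$. Put $r_k=\operatorname{dist}(x_k,\{z_1,z_2\})$.

Away from the ends of an alternating block, $r_k$ is small by (2.1). The reflection law, linearized at the two-periodic ray, is
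$$y_{k-1}+y_{k+1}=2\bigl(I+|z_1-z_2|\,\mathrm{II}\bigr)y_k.$$
Hence $r_{k-1}+r_{k+1}\ge(2+c)r_k$ there. So $r_k$ grows geometrically on each side of its minimum. By (6.1), $r_k\le\tau/2$ for only boundedly many $k$.

Call $k$ *regular* if $r$ is monotone on $[k-2l_0,k+2l_0]$, with all steps larger than $\tau$. We have shown that all but $C(l_0)$ indices of any alternating block are regular. If $k$ is regular, then by (6.1) no other vertex of $w$ is within $\tau$ of $x_k$, and the same holds for $x_{k+1}$. All of this also applies to $w'$.

**Step 2: a common segment.** Call $k$ and $k'$ *partners* if $|x_k-x'_{k'}|\le\rho$. Every index has a partner, and by (6.1) at most $C(l_0)$ of them. By property 1, partners of adjacent indices differ by at most $l_0$.

Take an alternating block of $2m_0+1$ letters in $w$, with centre $k_0$ and partner $k_0'$. The indices within $m_0/l_0$ of $k_0'$ have partners in this block, so they form an alternating block of $w'$. The indices within $m_0/l_0^2$ of $k_0$ have partners in that second block. For $m_0$ large, we can therefore find partners $k,k'$ that are both regular.

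Reverse the words if necessary so that $r$ increases near $k$ and $r'$ increases near $k'$. Let $l'$ be a partner of $k+1$, and let $l$ be a partner of $k'+1$. The steps exceed $\tau>2\rho$, so $l'\ge k'+1$ and $l\ge k+1$. Then
$$r'_{l'}\le r_{k+1}+\rho\le r_l+\rho\le r'_{k'+1}+2\rho,$$
which forces $l'=k'+1$. After renumbering $w'$, the two rays are within $\rho$ at both $k$ and $k+1$.

**Step 3: continuation.** By (S), for the next $3j_1$ steps the letters agree and the vertices stay within $\rho^{3/4}<\tau/2$. By property 2, $w$ has a regular index $i\in[k+j_1,k+2j_1]$.

The vertex $x_i'$ is within $\rho$ of some vertex of $w$. That vertex is within $\tau$ of $x_i$, so it is $x_i$. The same holds at $i+1$. The rays are thus again within $\rho$ at two consecutive indices, and we can repeat the argument.

Their itineraries therefore agree forever. Both words are primitive, so the lemma follows. ∎

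## 7. Existence of resonances

We compare upper and lower bounds for a sum over periodic rays. The use of a second moment for this purpose follows [JN].

Fix large integers $K\ll K'\ll N'$, and put $T=K\log\Lambda$. We apply Sections 4 and 6 with $K'$ in place of $K$. For a closed word with $n=|w|\le K'\log\Lambda$, let $\tilde A_w(\sigma,\zeta)$ be the Taylor polynomial of degree $N'$ in $\zeta$ of $\sum_{m<N'}(\sigma+\zeta)^{-m}A_{w,m}$. For $\sigma\in[\Lambda,2\Lambda]$ define
$$g_w(\sigma)=\frac1n\int_{\mathbb R}\tilde A_w(\sigma,\zeta)\,e^{i\zeta(L_w-T)-\zeta^2}\,d\zeta,\qquad S(\sigma)=\sum_wg_w(\sigma)e^{i\sigma L_w}.$$
Evaluating the Gaussian integrals gives
$$g_w=\frac{\sqrt\pi}{n}\,e^{-(L_w-T)^2/4}A_{w,0}\bigl(1+O(\Lambda^{-1/2})\bigr).\tag{7.1}$$
Let $G_w$ be the value of $|g_w|$ at $a=0$ and $\sigma=\Lambda$. The same computation gives
$$|g_w|\asymp G_w,\qquad|\partial_\alpha^mg_w|\le C_mG_w,\qquad|\partial_\sigma g_w|\le C\Lambda^{-1}G_w.\tag{7.2}$$

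**Lemma 12.** *Fix an obstacle and $\beta,\varepsilon>0$. There is $C_1$, independent of $K$, with the following property for large $K'$, $N'$ and $\Lambda$. If there is no resonance with*
$$|\operatorname{Re}\lambda-\sigma|\le2\log\Lambda,\qquad\operatorname{Im}\lambda\ge-\beta-\varepsilon,$$
*then $|S(\sigma)|\le\Lambda^{C_1}e^{-\beta T}$.*

*Proof.* By (F1), $\det(I-\mathcal M)$ has a holomorphic logarithm $\mathcal D$ in this region, up to any fixed height. Choose the branch given by (3.1) on $\operatorname{Im}\lambda=Y$. On that line $|\operatorname{tr}M^n|\le\Lambda^C2^{-n}$, so $|\mathcal D|\le\Lambda^C$.

Throughout the region, $\operatorname{Re}\mathcal D\le\|\mathcal M\|_{\rm tr}\le\Lambda^C$. Apply the Borel–Carathéodory inequality to discs of radius $Y+\beta+\varepsilon$ centred on $\operatorname{Im}\lambda=Y$. It gives
$$|\mathcal D|\le\Lambda^C\quad\text{for }|\operatorname{Re}\lambda-\sigma|\le\log\Lambda,\ -\beta\le\operatorname{Im}\lambda\le Y.$$
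This exponent does not involve $K$.

Consider
$$-\int_{iY-\log\Lambda}^{iY+\log\Lambda}\mathcal D(\sigma+\zeta)\,e^{-i\zeta T-\zeta^2}\,d\zeta.$$
By (3.1) and (3.3), this equals $S(\sigma)+O(\Lambda^{-N})$ for any prescribed $N$, provided $K'$ and then $N'$ are large enough.

Now shift the contour to $\operatorname{Im}\zeta=-\beta$. The vertical sides contribute $O(\Lambda^{-\infty})$, because of the Gaussian. The new horizontal side contributes $O(\Lambda^Ce^{-\beta T})$. ∎

**Lemma 13.** *Almost surely, for all large dyadic $\Lambda$, the inequality $|S(\sigma)|\ge\Lambda^{-1}e^{-\gamma T/2}$ holds on a subset of $[\Lambda,2\Lambda]$ of measure at least $\Lambda^{1-o(1)}$.*

*Proof.* **The weights.** Let $\gamma_0$ be the escape rate at $a=0$, so $\gamma_0=\gamma+o(1)$. Put $Z=\sum_wG_w^2$. By (7.1) and (2.2),
$$G_w^2\asymp n^{-2}\mu[w]\,e^{-\gamma_0L_w-(L_w-T)^2/2}\le Ce^{-\gamma_0T}\mu[w].$$
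Every infinite itinerary has an initial word with $L_w=T+O(1)$, and that word can be closed by adding at most two letters. Hence
$$Z\ge cT^{-2}e^{-\gamma_0T}.\tag{7.3}$$
Words with $n<\log\Lambda$ have $L_w\le T/2$, so their total weight is $O(\Lambda^{-\infty})$. By Lemma 10, the words that are not good contribute at most $e^{-cj}Z$ to $Z$.

Split $S=S_{\rm good}+S_{\rm bad}$, and let $\langle\cdot\rangle$ denote the average over $\sigma\in[\Lambda,2\Lambda]$. Since $\mathcal N=e^{o(j)}$, Proposition 9 gives
$$\mathbb E\langle|S_{\rm bad}|^2\rangle\le e^{-cj}Z,\qquad\mathbb E\langle|S|^4\rangle\le C\mathcal NZ^2.\tag{7.4}$$

**Related pairs.** For good words put
$$I_{ww'}=\bigl\langle g_w\overline{g_{w'}}\,e^{i\sigma(L_w-L_{w'})}\bigr\rangle.$$
Write $\langle|S_{\rm good}|^2\rangle=V_0+V_1$, where $V_0$ sums $I_{ww'}$ over related pairs and $V_1$ over unrelated pairs.

By Lemma 11, related good words have the same number of reflections, and their rays have equal length for every $a$. By (7.1), each term of $V_0$ has positive real part. Keeping only $w=w'$ gives $\operatorname{Re}V_0\ge cZ$ for every $a$.

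**Unrelated pairs.** Let $w\not\sim w'$. Integration by parts in $\sigma$, using (7.2), gives
$$|I_{ww'}|\le CG_wG_{w'}\min\bigl(1,(\Lambda|L_w-L_{w'}|)^{-1}\bigr).$$
By Lemma 8, $|\partial_\alpha(L_w-L_{w'})|\ge c\delta$ for some $\alpha$. So the event $|L_w-L_{w'}|\le\Lambda^{-1/2}$ has probability $O(\Lambda^{-1/4})$, and
$$\mathbb E|I_{ww'}|\le C\Lambda^{-1/4}G_wG_{w'}.$$

Expand $\mathbb E|V_1|^2$ into terms $\mathbb E(I_{w_1w_2}\overline{I_{w_3w_4}})$. By Lemma 8, such a term is negligible unless $(w_1,w_4)\sim(w_2,w_3)$. Each remaining term is at most $C\Lambda^{-1/4}\prod_iG_{w_i}$. Summing as in Proposition 9 gives
$$\mathbb E|V_1|^2\le C\Lambda^{-1/4}\mathcal NZ^2.\tag{7.5}$$

**Conclusion.** By (7.4), (7.5) and Markov's inequality, outside an event of probability $O(e^{-cj})$ we have
$$\langle|S|^2\rangle\ge cZ,\qquad\langle|S|^4\rangle\le e^jZ^2.$$
For $\Lambda=2^k$ we have $j\asymp k^{2/3}$, so these probabilities are summable. Almost surely, both bounds hold for all large $\Lambda$.

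By the Paley–Zygmund inequality in $\sigma$, we then have $|S|^2\ge cZ/2$ on a fraction at least $c'e^{-j}=\Lambda^{-o(1)}$ of $[\Lambda,2\Lambda]$. Now use (7.3). ∎

**Proof of Theorem 2.** Take $\omega$ for which Theorem 1 holds and Lemma 13 holds for all the countably many choices of $K,K',N'$. Given $\varepsilon>0$, apply Lemma 12 with $\beta=\gamma/2+\varepsilon$, and choose $K$ with $\varepsilon K>C_1+1$. Then
$$\Lambda^{C_1}e^{-\beta T}<\Lambda^{-1}e^{-\gamma T/2}.$$
So every $\sigma$ supplied by Lemma 13 is within $2\log\Lambda$ of the real part of a resonance with $\operatorname{Im}\lambda\ge-\gamma/2-2\varepsilon$.

There are therefore at least $\Lambda^{1-o(1)}$ such resonances with $\Lambda/2\le\operatorname{Re}\lambda\le3\Lambda$. By Theorem 1 they also satisfy $\operatorname{Im}\lambda\le-\gamma/2+\varepsilon$ when $\Lambda$ is large. This holds for every $\varepsilon>0$ and all large dyadic $\Lambda$, which proves the theorem. ∎
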